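# Cannon–Thurston maps for all finitely generated subgroups of hyperbolic free-by-cyclic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a finitely generated subgroup of a hyperbolic free-by-cyclic group $G$. We prove that the Cannon–Thurston map $\partial H\to\partial G$ exists and is uniformly finite-to-one. Nothing is assumed about the monodromy of $G$ or the distortion of $H$. This extends theorems of Mitra and Kapovich–Lustig on fibers and of Baker–Riley on hyperbolic hydra, and it applies to hyperbolic one-relator groups.

## 1. Introduction

Cannon and Thurston [CT] showed that the fiber of a closed hyperbolic 3-manifold fibering over the circle determines a continuous, finite-to-one map between boundaries. By the tameness and covering theorems, every finitely generated subgroup of a closed hyperbolic 3-manifold group is quasiconvex or a virtual fiber. So every such subgroup has a finite-to-one Cannon–Thurston map.

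For general hyperbolic groups the map need not exist [BR1]. Bhattacharyya, Halder, Lazarovich and Mj [BHLM] proved uniform finiteness for normal subgroups, vertex spaces and fibers of bundles, where existence was known, and asked whether finiteness always accompanies existence.

Hyperbolic free-by-cyclic groups are the two-dimensional counterparts of fibered 3-manifold groups. Their finitely generated subgroups are finitely presented [FH], hence hyperbolic [Ge].

**Question 1.1.** Does every finitely generated subgroup of a hyperbolic free-by-cyclic group admit a Cannon–Thurston map? Is the map finite-to-one?

We answer both parts affirmatively (see Theorem 5.4 and Section 6).

**Theorem A.** *Let $G$ be a hyperbolic group that is virtually free-by-cyclic, with free kernel of any rank. For every finitely generated subgroup $H\le G$, the Cannon–Thurston map $\partial H\to\partial G$ exists and is uniformly finite-to-one.*

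This covers one-relator groups with torsion by [KL], and all hyperbolic one-relator groups by the recent preprint [OAI].

**Sketch of the main idea.** We build a convex core for $H$ by attaching cells of a mapping torus to a compact complex and folding. An Euler characteristic count keeps the frontier of this process bounded, and each place is worked on boundedly often. Running the process backwards rewrites paths in $G$ as paths in $H$. The theorem follows once we know that points move along quasiconvex tracks during this rewriting.

We prove this by induction on the rank of the fiber. Outside the smaller mapping tori, each track follows one coset of a finitely generated subgroup $Q$. Bounded frontiers force the relevant part of this coset to have polynomial growth modulo $H$. A track meets each $H$-orbit boundedly often, so it has no room for an exponentially long detour. The subgroup $Q$ may itself be distorted, and a second induction deals with this.

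**A historical note.** For fibers and vertex groups, existence is due to Mitra [Mi1, Mi2]. Finiteness was proved in [KaL] for fully irreducible monodromy, and is known in general by [BHLM]. Mj [Mj] proved existence for Kleinian groups.

The 3-manifold dichotomy is false for free-by-cyclic groups: the hyperbolic hydra of [BDR] contain free subgroups of Ackermannian distortion (see also [Li1]). Baker and Riley [BR2] established existence for those examples. Our complexes develop the graph pairs of Feighn–Handel [FH] and Linton [Li1, Li2]. The rewriting is a form of coset enumeration.

**Organization of the paper.** Section 2 contains preliminaries. Section 3 constructs the convex core. Section 4 proves polynomial growth and deduces quasiconvexity of tracks. Section 5 proves the theorem for kernels of finite rank, and Section 6 completes the proof.

## 2. Preliminaries

The letter $C$ denotes a constant that may change from line to line.

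### 2.1. Hyperbolic spaces and Cannon–Thurston maps

For hyperbolic groups $H\le G$, a *Cannon–Thurston map* is a continuous extension $\partial H\to\partial G$ of the inclusion. We use the following standard facts.

- **(H1)** The map exists if for every $D$ there is $D'$ such that, whenever a $G$-geodesic between $h,h'\in H$ passes within $D$ of $1$, an $H$-geodesic between them passes within $D'$ of $1$ [Mi2].
- **(H2)** In a hyperbolic graph there are $\theta<1$ and $c>0$ such that $\sum_{x\in\alpha}\theta^{d(p,x)}\ge c$ for every edge path $\alpha$ and every $p$ on a geodesic joining its ends.
- **(H3)** In a hyperbolic graph, a path is a uniform quasigeodesic if the length of each subpath is bounded by a fixed polynomial in the distance between its ends.
- **(H4)** In a hyperbolic graph, a uniformly proper concatenation of boundedly many uniform quasigeodesics is a uniform quasigeodesic.

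### 2.2. Free-by-cyclic groups

Until Section 6, $G=F\rtimes_\phi\mathbb Z$ is hyperbolic and $F\neq1$ has finite rank. Thus $\phi$ has no periodic nontrivial conjugacy class. Our conclusions are unchanged on passing to finite-index subgroups, so we freely replace $\phi$ by a power.

**Proposition 2.1.** *A power of $\phi$ is represented by a graph map $f:\Gamma\to\Gamma$ with a possibly empty subgraph $\Gamma'$ whose components are invariant and carry proper nontrivial free factors. Calling the edges outside $\Gamma'$ top edges, one of the following holds.*

***Split case.*** *There is one top edge $e$, and $f(e)=uev$ with $u,v\subset\Gamma'$.*

***Expanding case.***

1. *Tightening $f^n(e)$ never cancels top edges, and the transition matrix of the top edges is primitive with leading eigenvalue greater than $1$.*
2. *At each vertex outside $\Gamma'$, the turns taken by the paths $f^n(e)$ form a connected graph.*
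3. *The number of top edges in the segment joining two distinct lifts of components of $\Gamma'$ is unbounded under iteration.*

*Proof.* Take a maximal proper periodic free factor system $\mathcal A$. Relative to $\mathcal A$, a power of $\phi$ is fully irreducible and has a simplicial train track representative [FM, Ly]. Realize its vertex groups by the components of $\Gamma'$. Leading eigenvalue $1$ gives the split case.

Otherwise we have (1), since imprimitivity would contradict maximality. If (2) failed, blowing up the offending vertices as in [BFH, §2] would produce a larger proper invariant free factor system.

For (3), the attracting lamination of the top edges is nongeometric, because $\phi$ has no periodic class. The classes not weakly attracted to it are therefore exactly those carried by a proper invariant free factor system [HM, Part III, Proposition 1.4 and Corollary 1.9]. This system contains $\mathcal A$, so it equals $\mathcal A$. Apply this to $aa'$, where $a,a'\ne1$ stabilize the two lifts. ∎

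We may assume that no edge of $\Gamma$ is a loop and that edges map to nontrivial reduced paths. Following [St], factor $f$ as a subdivision followed by folds,
$$q_i:\Gamma_i\to\Gamma_{i+1},\qquad i\in\mathbb Z/s,\qquad\Gamma_0=\Gamma.$$
Fold first inside $\Gamma'$, and afterwards fold onto its image whenever possible.

Let $X$ be the union of the mapping cylinders (compare [DKL]), and let $X'$ be the subcomplex swept out by $\Gamma'$. We call $i$ the *level* of $\Gamma_i$. The horizontal trees of $\widetilde X$ are indexed by an integer *height*.

A *peripheral space* is a component of the preimage of $X'$ in $\widetilde X$. Its cells and its stabilizer are also called *peripheral*. Peripheral subgroups are mapping tori with fibers of smaller rank. They are quasiconvex by *Mitra's retraction* [Mi1, Mi2]: nearest-point projection in each horizontal tree, onto subtrees that correspond under the gluing maps, is coarsely Lipschitz.

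A *sheet* is a component of the complement of the peripheral spaces. As $\widetilde X$ is simply connected, the incidence graph of sheets and peripheral spaces is a tree. We measure *sheet distance* through adjacent nonperipheral cells. In the split case each sheet is a quasigeodesic strip.

In the expanding case, let $\mathcal M$ be the directed graph whose vertices are the lifts of top edges, with an arrow $e\to e'$ when $e'\subset f(e)$. By Proposition 2.1(2) and the order of folding, its components correspond to the sheets. The stabilizer of a sheet acts freely and cocompactly on this component, so it is finitely generated.

For a horizontal segment $w$ at level $0$, let $w^+$ and $w^-$ be its tightened images under $f$ and a fixed homotopy inverse. We use bounded cancellation without comment. Hyperbolicity gives the *flaring inequality* [Br]
$$\max(|w^+|,|w^-|)\ge\Lambda|w|\quad\text{for all sufficiently long }w.\tag{2.1}$$
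On replacing $f$ by $f^k$, we can take $\Lambda$ to grow exponentially in $k$.

**Lemma 2.2.** *In the expanding case, $G$ is hyperbolic relative to its peripheral subgroups. For a finite set $c$ of nonperipheral 2-cells of $\widetilde X$, let $\partial c$ be the nonperipheral part of its boundary mod $2$. Then*
$$|c|\le C|\partial c|.\tag{2.2}$$

*Proof.* Free factor systems are malnormal, and by Proposition 2.1(3) no element outside $F$ stabilizes two peripheral spaces. So the peripheral subgroups form a malnormal quasiconvex family, and [Bo, Theorem 7.11] applies.

The linear relative isoperimetric inequality [Os] gives $c'$ with $\partial c'=\partial c$ and $|c'|\le C|\partial c|$. Finally $c'=c$, since the bottom edge of a lowest cell of $c+c'$ could not cancel. ∎

**Lemma 2.3.** *Let $H\le G$ be finitely generated and put $K=H\cap F$. Then $H\cap P$ is finitely generated for every peripheral subgroup $P$. Only finitely many $H$-orbits of peripheral spaces have nontrivial stabilizer in $K$.*

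*Proof.* This is standard if $H=K$, so let $H=K\rtimes\langle t\rangle$. The nontrivial groups $K\cap P$, up to conjugacy in $K$, form a free factor system of $K$. The direct sum of their abelianizations is thus a submodule of the Noetherian $\mathbb Z[t^{\pm1}]$-module $H_1(K)$. This proves the second assertion, and the first when $H\cap P\le F$.

Otherwise, pass to a finite-index subgroup and assume $t\in P$. We use an argument of Jaikin-Zapirain and Linton [JL]. The $\mathbb QH$-module
$$M=\ker\big(\mathbb Q[H/(H\cap P)]\to\mathbb Q\big)$$
is finitely generated. It is free over $\mathbb QK$, since $K\cap P$ is a free factor. Hence it has projective dimension at most one over $\mathbb QH$. The kernel $R$ of a surjection $\mathbb QH^d\to M$ is therefore projective, and it is a direct summand over $\mathbb QK$.

Let $\mathcal D_K$ be the universal division ring of fractions of $\mathbb QK$, and let $\mathcal D$ be the Ore division ring of $\mathcal D_K[t^{\pm1}]$. Then $\mathcal D\otimes R$ embeds in $\mathcal D^d$, so it is spanned by finitely many elements of $R$. Write $R$ as a summand of a free module. A coordinate that vanishes on those elements vanishes on $R$, so $R$ is finitely generated. Thus $\mathbb Q[H/(H\cap P)]$ is finitely presented, which means that $H\cap P$ is finitely generated. ∎

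## 3. Convex cores

Fix a finitely generated noncyclic $H\le G$, and put $X_H=H\backslash\widetilde X$. After passing to a power, either $H\le F$ or $H$ surjects onto $\mathbb Z$. Set
$$N=9\operatorname{rk}H,\qquad M=2N+2.$$
On passing to the $k$-th power, $\operatorname{rk}H$ grows at most linearly in $k$. So we may assume
$$\Lambda\ge10^4M.$$

### 3.1. Admissible complexes

Let $Y\to X$ be a combinatorial immersion and let $\Delta_i$ be the preimage of $\Gamma_i$. Let $U_i\subset\Delta_i$ consist of the vertices and edges that have a cell of $Y$ directly above them. Let $D_{i+1}\subset\Delta_{i+1}$ be the image of $U_i$.

Suppose $q_i$ folds edges $e_1,e_2$ with terminal vertices $v_1,v_2$. Number them so that $v_1$ is peripheral if either is. We call $Y$ *admissible* if:

- every vertex of $U_i$ over $v_2$ lies in a lift of $e_1\cup e_2$ contained in $U_i$;
- no component of any $\Delta_i$ or $U_i$ is a tree;
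- $Y$ is connected and $\pi_1Y$ maps isomorphically onto $H$.

By the first condition, $U_i\to D_{i+1}$ just folds these lifts, so it is a homotopy equivalence.

Write $\Delta^\circ$ for the core of a graph $\Delta$. The *exit set* at level $i$ is the closure of $\Delta_i^\circ\setminus U_i^\circ$. Its *arcs* are the pieces obtained by cutting at $U_i^\circ$ and at the branch points of $\Delta_i^\circ$; a circle component counts as an arc. A *handle* of a pair of graphs $(\Delta,U)$ is a nontrivial reduced path with no edge in $U$ that either has both ends in $U$ or is a cyclically reduced loop.

Define the *entry set* and its arcs using $D_i$ in place of $U_i$. The union of all exit and entry sets is the *front*.

**Lemma 3.1.** *There is a finite admissible $Y_0$ such that, whenever $H\cap F\cap P\ne1$, the group $H\cap P$ is carried by a component of the peripheral part of $Y_0$.*

*Proof.* If $H\le F$, take the core graph of $H$. Otherwise $H=K\rtimes\langle t\rangle$ is finitely presented. So for all large finitely generated $L'\le K$, it is the HNN extension of $L=\langle L',t^{-1}L't\rangle$ over $L'$.

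Take the core graph of $L$ at level $0$. Attach the successive mapping cylinders over the core graphs of $L'$, add the required lifts of $e_1\cup e_2$, and fold. The result is admissible. As $L'$ exhausts $K$, these complexes exhaust the bundle of core graphs of $K$, whose peripheral components carry the groups $H\cap P$. By Lemma 2.3, a finite stage suffices. ∎

**Lemma 3.2.** *Let $Y$ be admissible and $1\ne h\in H$. Any two horizontal axes of $h$ in $\widetilde Y$ are joined by a strip that is monotone in height. In particular, there is at most one at each height. Moreover, every $H\cap P$ is quasiconvex in $H$.*

*Proof.* The complex $\widetilde Y$ is a tree of trees. Along the segment of the underlying tree between the two axes, $h$ has an axis in every edge space. Distinct upward edge spaces in one horizontal tree are disjoint, and so are distinct downward ones. Hence the segment never turns.

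The last assertion is clear for cyclic groups. A noncyclic $H\cap P$ acts cocompactly on a peripheral component of $\widetilde Y_0$, and Mitra's retraction onto this component applies. ∎

**Lemma 3.3.** *Each exit set and each entry set of a finite admissible complex has at most $N$ arcs.*

*Proof.* The numbers $b_i=\chi(U_i)-\chi(\Delta_i)$ are nonnegative, and
$$\sum_i b_i=-\chi(Y)\le\operatorname{rk}H.$$
Branch points have valence at least three. So the exit set at level $i$ has at most $3b_i$ arcs that are not circle components.

Follow a circle component of an exit set downwards. Since $H$ is not cyclic, we reach a circle component of some $U_j^\circ$ that meets an exit arc. Distinct circles lead to distinct such components, so there are at most $6\sum b_j$ of them. The entry sets are treated in the same way. ∎

### 3.2. An exhaustion with bounded front

Let $\Sigma\subset\Delta_i$ be a core subgraph. To *push $\Sigma$ up*, attach the missing cells above its edges, together with the cells required by admissibility, and fold. To *push $\Sigma$ down*, attach a cell below each edge that has none, using $e_1$ when there is a choice, then add the required cells and fold.

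Both operations amount to attaching discs at vertices and folding. They are surjective on fundamental groups, and they preserve admissibility.

Fix a number $g$ much larger than all constants depending on $X$ and $Y_0$. An *upward round* consists of the following steps.

1. Push up the union of $U_0^\circ$ and all handles of $(\Delta_0^\circ,U_0^\circ)$ of length at most $g$.
2. For $i=1,\dots,s-1$ in turn, push up $\Delta_i^\circ$.

A *downward round* is defined symmetrically. Starting from $Y_0$, alternate the two kinds of round. Let $Y_m$ be the complex after $m$ pushes, and let $Y_\infty$ be the direct limit.

**Lemma 3.4.** *There is $B$ with the following properties.*

1. *The front of $Y_m$ has at most $B$ edges, and each push attaches at most $B$ cells. Each unbranched embedded path or circle in $\Delta_i^\circ$ has length at most $B$.*
2. *At the end of a round, every subpath $w$ of an exit arc at level $0$ has $|w^-|\le2g$. Every subpath $w$ of an entry arc at level $0$ has $|w^+|\le2g$.*

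*Proof.* Every vertex of $\Delta_i$ lies within a distance $c_0$ of $\Delta_i^\circ$, where $c_0$ depends only on $X$ and $Y_0$. Indeed, this holds for newly attached cells, and immersions map cores into cores.

Consider an arc just after a push, say of $\Sigma$ upwards from level $i$. Immersions do not lower valences. So if the arc contains the image of an old core edge, it lies in the image of an old arc. If not, then either its length is bounded in terms of $c_0$, or its middle consists of new edges. In the latter case it is an exit arc at level $i+1$. Up to bounded ends, it is then the image of a path in $\Sigma\setminus U_i^\circ$ that passes no branch point of $\Sigma$.

At levels other than $0$, arcs of this last kind are pushed at the very next step. So the arcs remaining at those levels between rounds have length bounded independently of $g$.

Now trace an exit arc at level $0$ back through the round that created it. Up to ends bounded independently of $g$, it comes either from one of these short arcs or from a subpath of a handle of length at most $g$. This proves (2) and bounds the lengths of all arcs. Lemma 3.3 then bounds the front and the number of attached cells. The same three alternatives bound the unbranched paths and circles of $\Delta_i^\circ$. ∎

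Away from the front, the graphs $\Delta_i^\circ$, $U_i^\circ$ and $D_i^\circ$ agree. Thus, if a reduced path in $\Delta_i^\circ$ stays far enough from the front, its images one period up and down lie in $\Delta_i^\circ$, after removing bounded ends.

### 3.3. Forests

Fix a level. In this subsection $w^\pm$ denotes the image over a fixed number of periods, chosen so that (2.1) holds at this level with constant $100$.

**Lemma 3.5.** *Let $\Xi$ be a finite horizontal forest in a complex immersed in $X$, with $b$ edges declared bad. Suppose that for every reduced path $w\subset\Xi$ without bad edges, the images $w^\pm$ lie in $\Xi$ after removing bounded ends. Then any $p$ edge-disjoint paths in $\Xi$ have total length at most $C_1(p+b)$, where $C_1$ depends only on $X$ and the bound on the ends.*

*Proof.* Take $C_1$ large. Choose a family of edge-disjoint paths that maximizes $\lambda-C_1p$, where $\lambda$ is its total length and $p$ is the number of paths. Every member has length at least $C_1$, so $C_1p\le\lambda$. We may assume that the members that flare upwards have total length at least $\lambda/2$.

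Cut these members at the bad edges, take the trimmed images, and discard those of bounded length. We obtain at most $p+b$ paths of total length at least $50\lambda-C(p+b)$.

Two of them overlap in boundedly many edges, since a long common subpath would pull back to a common edge. By bounded valence, each edge lies in boundedly many of them. Their union is a forest with at most $2(p+b)$ leaves, and all overlaps are near its branch points or near endpoints of the paths. So the union has length at least $50\lambda-C(p+b)$. It also splits into at most $2(p+b)$ edge-disjoint paths.

If $C_1\ge C$, maximality gives
$$50\lambda-3C_1(p+b)\le\lambda.$$
Hence $\lambda\le C_1b$, so the maximum of $\lambda-C_1p$ is at most $C_1b$. ∎

Call a component of the peripheral part of $Y_m$ *real* if it meets the image of $Y_0$, and a *ghost* otherwise.

**Proposition 3.6.** *The following bounds are independent of $m$.*

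1. *There is $D_0$ such that a reduced horizontal path of length $D_0$ in $X_H$ has at most one lift to the core graphs of $Y_m$.*
2. *During the entire construction, boundedly many cells are attached over each cell of $X_H$.*
3. *Every vertex of a ghost is joined to a nonperipheral edge by a bounded path in that ghost.*

*Proof.* (1) Let $\Xi$ be the off-diagonal part of $\Delta_i^\circ\times_{X_H}\Delta_i^\circ$. It is a forest by Lemma 3.2. Let $u$ be the largest number of lifts of an edge of $X_H$ to $\Delta_i^\circ$. Declare an edge of $\Xi$ bad if either coordinate is near the front. Then Lemma 3.5 applies with $b\le Cu$.

Extend each of the $u$ lifts to a reduced path of length $2C_1$. By the pigeonhole principle, some path of that length has at least $u/C$ lifts. If $u$ is large, pairs of these give at least $u^2/C$ edge-disjoint paths of length $2C_1$ in $\Xi$. Lemma 3.5 yields $u^2\le Cu$, so $u$ is bounded. Applying the lemma with $p=1$ now bounds the lengths of paths in $\Xi$.

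(2) Each attachment takes place next to an edge of the front that is then pushed. Extend this edge to a core path of length $D_0$. That path persists in all later complexes, and the edge stays pushed. By (1), a later attachment in the same direction, over the same edge of $X_H$, must correspond to a different path in $X_H$. There are boundedly many such paths.

(3) A ghost has no horizontal loop. Otherwise Lemma 3.1 gives a real component of $\widetilde Y_m$ over the same peripheral space, invariant under the corresponding element $h$. Since $h$ is elliptic in the underlying tree, it has a horizontal axis in that real component. The strip of Lemma 3.2 is peripheral and joins the two components, a contradiction.

Apply Lemma 3.5 to the part of $\Delta_i^\circ$ lying in ghosts. Its paths have bounded length. Every core vertex lies on a bi-infinite reduced path, and every other vertex is near the core. ∎

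### 3.4. Quasiconvexity

**Proposition 3.7.** *The map $\widetilde Y_\infty\to\widetilde X$ is a quasi-isometric embedding.*

*Proof.* The front of $Y_\infty$ lies at level $0$. Write $\Delta,U,D$ for its three core graphs at that level. Neither $(\Delta,U)$ nor $(\Delta,D)$ has a handle of length at most $g$.

A reduced path $w$ of length at most $g$ in the exit set is therefore embedded, and consists of at most $N+1$ subpaths of arcs. The same holds in the entry set. By Lemma 3.4,
$$|w^-|\le Mg\ \text{ in the exit set},\qquad |w^+|\le Mg\ \text{ in the entry set}.\tag{3.1}$$
We use only (3.1) and the fact that handles are longer than $g/2$.

*Step 1: extending upwards.* For an immersed graph $\Sigma$, let $f_\#\Sigma$ be the core graph obtained by applying $f$ and folding. Put $\Delta^{(0)}=\Delta$, and obtain $\Delta^{(n+1)}$ by folding $\Delta\cup_Df_\#\Delta^{(n)}$. We prove by induction that:

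- $\Delta$ embeds in $\Delta^{(n)}$, and handles of $(\Delta^{(n)},\Delta)$ are longer than $10g$;
- every reduced path $w$ of length at most $10g$ outside $\Delta$ has $|w^-|\le g/50$.

Let $u$ be a reduced path of length $g/100$ in $\Delta^{(n)}$ whose subpaths in $U$ have length at most $C$. It meets $U$ in at most one subpath. Each of the remaining pieces meets $\Delta$ in at most one subpath. Hence $|u^-|\le3Mg<\Lambda|u|$, and (2.1) gives $|u^+|\ge100g$.

Every handle of $(\Delta^{(n)},U)$ contains such a path. So $D$ embeds in $f_\#\Delta^{(n)}$, and the handles of this pair are longer than $80g$. Moreover, a path $w$ of length at most $80g$ outside $D$ pulls back, up to bounded ends, to a path whose subpaths in $U$ have length at most $C$. This path must be shorter than $g/100$, so $|w^-|\le g/50$.

No path of length $g/10$ can then be read both in $\Delta\setminus D$ and in $f_\#\Delta^{(n)}\setminus D$. By (3.1), it would violate (2.1). In both graphs the $g/10$-neighborhood of $D$ consists of $D$ with trees attached. Thus folding only identifies subtrees of depth less than $g/10$. This completes the induction.

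Let $\Delta^+$ be the direct limit, and let $Y^+$ be the mapping torus of the induced map $\Delta^+\to f_\#\Delta^+\subset\Delta^+$. It has fundamental group $H$ and coarsely contains $Y_\infty$.

*Step 2: retracting.* For a point $x$ of level $0$ in $\widetilde Y^+$, let $d(x)$ be its horizontal distance from the preimage of $\Delta$. While $d(x)>2g$, move $x$ one period down. Then move it to a nearest point of that preimage. The procedure terminates, since moving down takes $\Delta^{(n)}\setminus\Delta$ to $\Delta^{(n-1)}$.

Two points at horizontal distance at most $g$, both with $d>2g$, stay within distance $g$ after moving down. If $2g<d(x)\le4g$, the path from $x$ to $D$ shrinks to length at most $g/50$. So the procedure stops after one more step, at a point close in $\widetilde Y_\infty$ to the nearest point to $x$. Finally, points with $d\le4g$ at distance at most $g$ have nearest points in the same lift of a component of $\Delta$, because handles are longer than $10g$.

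The procedure therefore defines a coarsely Lipschitz retraction $\widetilde Y^+\to\widetilde Y_\infty$.

*Step 3: extending downwards.* The complex $Y^+$ has no exit set. Its entry set satisfies (3.1), with handles longer than $4g/5$. Repeat Steps 1 and 2 downwards. The resulting complex has no front, so its universal cover is a bundle of subtrees of the horizontal trees of $\widetilde X$. Mitra's retraction maps $\widetilde X$ onto it. Composing the three retractions proves the proposition. ∎

## 4. The geometry of sheets

### 4.1. Polynomial growth

In this subsection we are in the expanding case. A path is *legal* if tightening its iterates never cancels top edges. For a horizontal subtree $S$ of level $0$ without leaves, let $S^n$ be the subtree without leaves whose boundary is $f^n(\partial S)$.

Fix a large $\ell$. A top edge $e$ is *certified in $S$* if it lies in a legal path $w_1ew_2\subset S$ with $|w_j|=\ell$ and $|w_j^+|\ge\Lambda\ell$.

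**Lemma 4.1.**

1. *If $e$ is certified in $S$, every top edge of $f(e)$ is certified in $S^1$.*
2. *For every $R$ there is $D$ with the following property. Suppose every segment of length $R$ in $S$ contains a branch point, and let $e\subset S$ be a top edge. Then some $S^n$ with $n\le D$ has a certified edge within sheet distance $D$ of $e$.*

*Proof.* (1) The trimmed image of $w_1ew_2$ is legal, lies in $S^1$, and extends more than $\ell$ beyond each top edge of $f(e)$. A subpath $v$ of length $\ell$ has $|v^-|\le2\ell+C$. So $|v^+|\ge\Lambda\ell$ by (2.1).

(2) The pairs $(S,e)$ under consideration form a compact space modulo $G$, and having a given certified edge in $S^n$ is an open condition. It therefore suffices to rule out *bad* pairs, those for which no $S^n$ has a certified edge in the sheet of $e$. Bad pairs form a compact set.

*Step 1: legal paths are short.* By expansion and bounded cancellation, there is $C_0$ such that a legal path in $S$ with $C_0$ top edges contains a top edge $e'$ whose tightened iterates lie in the trees $S^n$. Every subpath of length $\ell$ of such an iterate flares upwards. Otherwise its successive preimages would grow all the way back to $e'$. High iterates of $e'$ thus contain certified edges.

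So for a bad pair, no $S^n$ contains a legal path with $C_0$ top edges, all in the sheet of $e$.

*Step 2: exponentially many paths.* Remove from $S$ the top edges of other sheets, and let $S'$ be the component containing $e$. Call a peripheral component of $S'$ *marked* if it is infinite or touches a removed edge.

There is at most one marked component. If there were two, we could choose a line of $S$ through both, each of whose ends either stays in the marked component or leaves it through another sheet. The incidence graph of sheets and peripheral spaces is a tree. So every iterate of this line contains the segment between the two peripheral subtrees. That segment has unboundedly many top edges by Proposition 2.1(3), while its number of illegal turns does not increase. This contradicts Step 1.

Now call a peripheral component *large* if it has diameter at least $D_1$ or touches a removed edge. By compactness, we can choose $D_1$ so that, in every bad pair, large components are more than $10R$ apart.

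From $e$ we can reach a branch point without meeting a large component. At a branch point outside the large components, at most one direction meets a large component before or at the next branch point. This cannot happen at two consecutive branch points. Hence the number of reduced paths of length $\rho$ that start at $e$ and avoid large components grows exponentially in $\rho$.

*Step 3: polynomially many paths.* Let $w_0$ be one of these paths. Obtain $w_{j+1}\subset S^{j+1}$ from $w_j^+$ by trimming bounded ends, and let $a_j$ count its top edges. Illegal turns do not increase in number, so Step 1 gives
$$a_n\le C(a_j+1)\qquad(j\le n).$$
Apply (2.2) to the cells between $w_0$ and $w_n$. This gives
$$\sum_{j<n}a_j\le C(a_0+a_n+n).$$
Together these inequalities give $a_{j+n_0}\le a_j/2+C$ for some fixed $n_0$. Therefore $a_n\le C$ for some $n=O(\log\rho)$.

Recover $w_0$ from $w_n$ and the trimmed ends. It is the reduction of a product of boundedly many paths. Each is either peripheral or belongs to a list of at most $C^n$ paths of length at most $C^n$. So $w_0$ is a concatenation of boundedly many subpaths of such paths, and its peripheral subpaths have length at most $D_1$. This leaves only polynomially many possibilities in $\rho$, contradicting Step 2. ∎

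Put $\mathcal N=H\backslash\mathcal M$.

**Proposition 4.2.** *There are a set $E$ of vertices of $\mathcal N$ and a number $d$ such that:*

1. *the image of every nonperipheral cell of $Y_\infty$ is within bounded sheet distance of $E$;*
2. *only finitely many arrows join $E$ to its complement;*
3. *every ball of radius $r\ge1$ in $\mathcal N$ contains at most $Cr^d$ elements of $E$.*

*Proof.* Let $E_m$ be the image of the set of top edges of $Y_m$. Let $S_m\subset E_m$ be the image of those certified in the universal covers of the components of $\Delta_0^\circ$. By Lemmas 3.4 and 4.1(1), boundedly many arrows leave $S_m$.

The finite graph $G\backslash\mathcal M$ is strongly connected. So it has positive weights on its arrows with equal inflow and outflow at each vertex. Lift these weights to $\mathcal N$. The total weights entering and leaving the finite set $S_m$ agree. Thus boundedly many arrows enter $S_m$.

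Every attached nonperipheral cell is within bounded sheet distance of a nonperipheral core edge. Unless that edge is near the front, we can follow it down to a top edge of $\Delta_0^\circ$. Circle components of $\Delta_0^\circ$ lie near the front, since their lengths are bounded and $\phi$ has no periodic class. Lemma 4.1(2) applies to the other components, by Lemma 3.4.

Hence all but boundedly many elements of $E_m$ are within bounded distance of $S_m$. As $S_m$ has bounded boundary, $|E_m\setminus S_m|$ is bounded. So the sets $E_m$ have bounded boundary too. They are nested, and $|E_{m+1}\setminus E_m|$ is bounded.

Let $E=\bigcup E_m$. This gives (2), and gives (1) after adding finitely many vertices.

Order $E$ by time of appearance. Every initial segment is joined to the rest by at most $c$ edges, for some constant $c$. Such an ordering forces polynomial growth, by the following standard argument. In a rooted subtree of depth at most $r$, remove the path from its first vertex to its last. At most $Cr$ rooted subtrees remain, each of depth at most $r$, and each with an ordering whose cuts have at most $c-1$ edges. By induction the subtree has at most $(Cr)^c$ vertices.

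So balls in the graph induced on $E$ have polynomial size. A path in $\mathcal N$ can enter $E$ only through finitely many arrows, and (3) follows. ∎

### 4.2. Paths of bounded multiplicity

We again allow both cases of Proposition 2.1. The *multiplicity* of a path is the largest number of its vertices, counted with repetition, in one $H$-orbit.

**Proposition 4.3.** *Let $H,Q\le G$ be finitely generated, fix a word metric on $Q$, and let $\mu\ge1$. There are $r_0$ and $L$ with the following property. Let $\sigma$ be a left translate of a geodesic of $Q$, and suppose that:*

1. *$\sigma$ has multiplicity at most $\mu$;*
2. *for each vertex $x$ of $\sigma$ and $1\le r\le r_0$, the set $xB_Q(r)$ meets at most $\mu r^\mu$ orbits of $H$.*

*Then $\sigma$ is an $L$-quasigeodesic of $G$.*

*Proof.* We induct on the rank of $F$. The assertion is clear for cyclic $Q$. Otherwise $Q$ grows exponentially, whereas cyclic subgroups of $G$ have uniformly linear growth. So for large $r_0$, condition (2) forces $H\cap xQx^{-1}$ to be noncyclic and to contain a nontrivial element that moves $x$ a bounded distance.

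*Peripheral subpaths.* Consider a subpath whose ends are within a fixed distance of one peripheral space. By Lemmas 2.3 and 3.2, applied to $Q$, it fellow travels a geodesic in a coset of some $Q\cap P$. Only finitely many conjugacy classes of $Q\cap P$ occur.

If $Q\cap P$ is cyclic, the subpath is a uniform quasigeodesic. Otherwise conditions (1) and (2) pass to the new geodesic, with changed constants. They force the $H$-stabilizer of the peripheral space to be noncyclic. By Lemma 2.3, only finitely many pairs of subgroups arise in this way. The inductive hypothesis in $P$ then shows that the subpath is a uniform quasigeodesic.

*The split case.* Let $Z_1,\dots,Z_n$ be the strips separating the ends of $\sigma$, in order. Subdivide $\sigma$ where it first crosses each of them. The pieces are uniform quasigeodesics, by the preceding paragraph.

Fix $\kappa$ so large that $Z_i$ and $Z_{i+\kappa}$ are far apart compared with the hyperbolicity and quasiconvexity constants. There is then a point $b_i$ close to every geodesic between these two strips. By (H4), any $3\kappa$ consecutive pieces form a uniform quasigeodesic. So both $\sigma$ and the geodesic with the same ends pass uniformly close to the points $b_{j\kappa}$, in order. Summing lengths between these points bounds $|\sigma|$ linearly in the distance between its ends. The same applies to every subpath.

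*The expanding case.* Each vertex of $\sigma$ is near the axis of an element of $H$. By Proposition 3.7, $\sigma$ therefore fellow travels the image $\sigma'$ of an edge path in $\widetilde Y_\infty$. The path $\sigma'$ has bounded multiplicity. By Proposition 4.2, every ball of radius $r$ in a sheet contains at most $Cr^d$ of its nonperipheral edges.

Let $\gamma$ be a path with the same ends as $\sigma'$ and with the least possible number $n$ of nonperipheral edges. Let $c$ be the set of nonperipheral cells with $\partial c=\sigma'+\gamma$.

For $x\in c$, let $c_r$ be the part of $c$ within sheet distance $r$ of $x$. Applying (2.2) to $c_r$ gives
$$|c_{r+1}|\ge(1+\varepsilon)|c_r|-C\,|\partial c\cap B(x,r+1)|$$
for a uniform $\varepsilon>0$. Since $c$ is finite, iteration gives
$$1\le C\sum_{e\in\partial c}(1+\varepsilon)^{-d(x,e)},$$
where $d(x,e)$ is sheet distance. If $x$ is farther than a uniform constant $R$ from $\sigma'$, the edges of $\sigma'$ contribute less than $1/2$ to the right side. In that case $x$ is within sheet distance $C\log(n+2)$ of $\gamma$.

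Thus $c=c'+c''$, where $c'$ lies within distance $R$ of $\sigma'$ and $|c''|\le(n+2)^C$. The chain
$$\sigma'+\partial c'=\gamma+\partial c''$$
has polynomially many edges, all uniformly near the coset of $Q$ containing $\sigma$. After collapsing the peripheral spaces, it contains a path between the ends of $\sigma'$.

Let $\widehat Q$ be this coset, coned off along all peripheral spaces that meet a suitable fixed neighborhood of it. Their stabilizers form a malnormal quasiconvex family with finitely many conjugacy classes. Let $\widehat G$ be the coned-off graph of $G$. We have shown that, between any two points of $\sigma$, distance in $\widehat Q$ is polynomially bounded by distance in $\widehat G$.

Let $\widehat\sigma$ be a geodesic of $\widehat Q$ with the same ends as $\sigma$. Its group vertices lie uniformly near $\sigma$ [Hr, §8]. By (H3), it is a uniform quasigeodesic of $\widehat G$. It uses each cone point at most once. Each of its peripheral jumps has comparable lengths in $Q$ and in $G$, by the paragraph on peripheral subpaths. Bounded coset penetration and the distance formula for relatively hyperbolic groups [Os, Si] now bound $|\sigma|$ linearly in the $G$-distance between its ends. The same applies to every subpath. ∎

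**Corollary 4.4.** *Let $\alpha$ be a path with bounded steps and bounded multiplicity. Suppose it stays within bounded distance of the cells of a single sheet that lie in the image of $\widetilde Y_\infty$. Then a $G$-geodesic joining its ends lies in a uniform neighborhood of $\alpha$.*

*Proof.* This is clear if the sheet is a strip. In the expanding case, regard $\alpha$ as a path in a coset of a sheet stabilizer $Q$. By Proposition 4.2, each $Q$-ball of radius $r$ contains at most $Cr^d$ vertices of $\alpha$. By (H2), a $Q$-geodesic $\sigma$ with the same ends lies in a uniform neighborhood of $\alpha$. So $\sigma$ has bounded multiplicity and projects near $E$.

Only boundedly many vertices of $\sigma$ project within $Cr_0$ of the finite boundary of $E$. At the other vertices, the ball of radius $r_0$ projects into $E$, so Proposition 4.3(2) holds with $\mu$ independent of $r_0$. Thus $\sigma$ is a concatenation of boundedly many uniform quasigeodesics of $G$. ∎

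## 5. Existence and finite fibers

### 5.1. Tile systems

**Definition 5.1.** A *tile system* for $H\le G$ consists of a map $r:G\to H$ and a set of *tiles*. Each tile has a *position* in $G$ and two *feet* in $H$. There must be a constant $C$ and a function $\Phi$ such that the following hold.

- **(T1)** Every edge $xy$ of the Cayley graph has a tile positioned at an endpoint, with feet $r(x),r(y)$.
- **(T2)** A tile is either *terminal*, with feet within $C$ of its position, or has a finite list of *children* positioned within $C$ of it. The pairs of feet of the children concatenate to join its two feet. The list may be empty if these feet agree. There is no infinite chain of successive children.
- **(T3)** At most $C$ tiles have any given position.
- **(T4)** For every chain of successive children, a geodesic between its first and last positions lies in the $C$-neighborhood of its set of positions.
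- **(T5)** If a tile is positioned within $D$ of $H$, then its feet, and the positions and feet of all its descendants, lie within $\Phi(D)$ of its position.

The existence of a tile system is unaffected by passing to finite-index subgroups or by replacing the Cayley graph with $\widetilde X^{(1)}$.

**Proposition 5.2.** *Every finitely generated $H\le G$ has a tile system.*

*Proof.* We induct on the rank of $F$. For cyclic $H$ only Step 4 is needed, with an orbit of $H$ in place of $\widetilde Y_\infty$. So let $H$ be as in Section 3. All choices below are made equivariantly.

*Step 1: initial tiles.* Let $\Theta_0\subset X_H^{(1)}$ be the image of $Y_0^{(1)}$, together with the full 1-skeleton of each peripheral component of $X_H$ that it meets. By Lemma 2.3 and induction, there are tile systems on the corresponding peripheral spaces.

Only finitely many orbits of other vertices and edges lie over $\Theta_0$. Give those vertices nearby feet, and give those edges terminal tiles.

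*Step 2: replaying the construction.* Starting from $\Theta_0$, repeat the attachments of Section 3.2. Attach the boundary loop of each cell at the corresponding vertex, and fold one pair of edges at a time. Omit attachments made to push a peripheral edge whose image lies in $\Theta_0$, since those loops are already present. Fold onto an edge of $\Theta_0$ whenever possible.

The graph $Y_m^{(1)}$ maps to the graph obtained after the $m$-th push. The graph $\Theta_0$ always stays embedded, because it embeds in $X_H$.

Work in the $H$-covers of these graphs, which map to $\widetilde X$. Every vertex has a foot and every edge has a current tile. The new vertices of an attached loop take the foot of the attaching vertex. Its edges receive tiles with no children.

Suppose a fold identifies edges $e_1,e_2$ with distinct terminal vertices $v_1,v_2$. Number them so that $v_2$ is not over $\Theta_0$. Keep the foot of $v_1$. Each surviving edge at $v_2$ receives a new tile, whose children are its old tile and those of $e_1,e_2$. If both ends of an edge are affected, make this correction at both. A fold with $v_1=v_2$ just discards an edge not over $\Theta_0$.

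By Proposition 3.6(2), boundedly many edges are ever created over each edge of $X_H$. Each fold destroys one of them. So boundedly many folds occur near each place, and boundedly many tiles are created at each position. In particular, every edge of $\widetilde Y_\infty$ eventually has a fixed tile.

Creation times strictly decrease along a chain of the new tiles. Such a chain therefore contains at most one tile from each $H$-orbit, and its positions form a path of bounded multiplicity.

*Step 3: chains stay near one sheet.* We label each edge not over $\Theta_0$ by a sheet. We maintain two properties: a nonperipheral edge is labeled by its own sheet, and all edges at a vertex not over $\Theta_0$ have the same label.

The cells attached to push a nonperipheral edge lie in its sheet or are peripheral. Give their edges that label. The cells attached to push a peripheral edge are peripheral, by our convention in Section 3.1, and their edges inherit its label.

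Folds preserve both properties. At a vertex not over $\Theta_0$, the two folded edges have the same label. At a vertex over $\Theta_0$, either they are nonperipheral and lie in the same sheet, or one of them is over $\Theta_0$.

Consequently the label is constant along a chain of new tiles. By Proposition 3.6(3), each of these tiles is near a nonperipheral cell of $\widetilde Y_\infty$ in the labeling sheet. Corollary 4.4 gives (T4) for these chains.

*Step 4: the rest of $\widetilde X$.* The image $Z$ of $\widetilde Y_\infty$ is quasiconvex by Proposition 3.7. For each vertex of $Z$, choose a preimage and let $r$ take the value of its foot. For each vertex outside $Z$, choose a neighbor closer to $Z$, and let $r$ take the same value at both.

Starting from the ends of an edge, these choices give two uniformly fellow-traveling geodesics to $Z$. Use the successive pairs of points as tiles, each with the next pair as its only child. Once a pair reaches $Z$, take as its children the tiles along a bounded path in $\widetilde Y_\infty$ joining the corresponding preimages. Such a path exists by Proposition 3.7.

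Conditions (T1)–(T3) now hold. Every chain consists of at most three parts: a geodesic from this step, a chain from Step 2, and a peripheral chain. This gives (T4). Each tile has finitely many descendants, and only finitely many orbits of tiles lie within a given distance of $H$. Together with the inductive hypothesis on peripheral spaces, this gives (T5). ∎

### 5.2. Proof of the main theorem

Fix a tile system for $H$, which we may assume is noncyclic. Given an edge path $\gamma$ in $G$, replace its edges by their tiles and expand until only terminal tiles remain. Their feet form a path $r(\gamma)$ in $H$ with bounded steps.

**Lemma 5.3.** *There is $R$ with the following property. If $\gamma$ is a geodesic of $G$ and $\alpha$ is a subpath of $r(\gamma)$, then an $H$-geodesic $\lambda$ joining the ends of $\alpha$ lies in the $R$-neighborhood of $\alpha$.*

*Proof.* First suppose that a $G$-geodesic between $a,a'\in\alpha$ passes within $D$ of a point $p\in H$. We claim that $d_H(p,\alpha)$ is bounded in terms of $D$.

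Join $a$ and $a'$ to edges $e,e'$ of $\gamma$ by their chains. By (T4), $p$ is near one of these chains or near the part of $\gamma$ between $e$ and $e'$. In the first case, (T5) puts $a$ or $a'$ near $p$. In the second, it puts a point of $\alpha$ between $a$ and $a'$ near $p$. This proves the claim.

It now suffices to produce such $a,a'$, with a uniform $D$, whenever $p\in\lambda$ is sufficiently far from $\alpha$. Regard $\alpha$ and $\lambda$ as edge paths in $\widetilde Y_0$. Choose a finite mod $2$ chain $c$ whose full boundary is $\alpha+\lambda$.

Away from $\alpha\cup\lambda$, the bottom edges of the cells of $c$ at a given height locally form a cycle. Its image under the next fold or subdivision is the cycle at the next height. A single fold cannot kill a nonzero local cycle. So from any cell of $c$ we can move up, and also down, in bounded steps inside $c$ until we come near $\alpha\cup\lambda$. These paths are monotone in height, so they are uniform quasigeodesics in both $H$ and $G$.

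Fix a large constant $D_1$, and let $y,y'\in\lambda$ be at distance $D_1$ on either side of $p$. There is a cell $x$ of $c$ at distance about $D_1$ from $\lambda$ that projects near $y$. To see this, cut $\widetilde Y_0$ according to which side of $y$ a vertex projects to. The path $\lambda$ crosses the cut an odd number of times. The boundary of the part of $c$ within distance $D_1$ of $\lambda$ crosses it an even number of times. As $\alpha$ is far away, the extra crossing gives $x$. Choose $x'$ similarly for $y'$.

One half of the monotone quasigeodesic through $x$ stays at least $D_1/2$ from $\lambda$. This half projects near $y$ and ends near some $a\in\alpha$. Likewise we obtain a path from $x'$ to some $a'\in\alpha$ that projects near $y'$.

These two paths diverge uniformly in $H$, since their projections are far apart. By (H4), joining them by a bounded path from $x$ to $x'$ gives a uniform quasigeodesic of $G$. So a $G$-geodesic from $a$ to $a'$ passes uniformly near $p$. ∎

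**Theorem 5.4.** *Let $G=F\rtimes\mathbb Z$ be hyperbolic, with $F$ free of finite rank. For every finitely generated $H\le G$, the Cannon–Thurston map exists and is uniformly finite-to-one.*

*Proof. Existence.* Let $\gamma$ be a $G$-geodesic from $h\in H$ to $h'\in H$ passing within $D$ of $1$. Split it near $1$ into $\gamma_-$ and $\gamma_+$. By (T5), the paths $r(\gamma_-)$ and $r(\gamma_+)$ join a point near $1$ to points near $h$ and $h'$.

Let $b$ be a center of the $H$-triangle with vertices $1,h,h'$. By Lemma 5.3, $b$ is near points $a_\pm\in r(\gamma_\pm)$. Their chains lead to edges of $\gamma_\pm$, and the part of $\gamma$ between these edges passes near $1$. By (T4), the point $1$ is near one of the two chains. By (T5), $a_-$ or $a_+$ is near $1$. Thus $d_H(1,b)$ is bounded in terms of $D$, and (H1) applies.

*Finite fibers.* Let $\xi_1,\dots,\xi_n\in\partial H$ be distinct points with the same image $z$. Choose, in this order:

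- a radius $\rho$ that is large compared with $n$ and all Gromov products $(\xi_i|\xi_j)_1$ with $i\neq j$;
- a point $q$ sufficiently far along a $G$-ray from $1$ to $z$;
- points $h_i\in H$ sufficiently far along rays to the $\xi_i$.

Let $\gamma_i$ be a $G$-geodesic from $h_1$ to $h_i$. We can arrange that every geodesic from $\gamma_i$ to a point near $B_H(1,\rho)$ passes uniformly near $q$.

By (T4), every chain from an edge of $\gamma_i$ to a terminal tile with a foot in $B_H(1,\rho)$ contains a tile uniformly near $q$. By (T3), the number of tiles this near $q$ is at most a constant $N_0$ depending only on the tile system.

Expand each $\gamma_i$, stopping whenever one of these tiles appears. We see that $r(\gamma_i)$ is a concatenation of expansions of these tiles and of paths avoiding $B_H(1,\rho)$.

Form a graph whose vertices are the points $r(h_i)$ and the feet of these tiles. Draw a red edge between the two feet of each such tile. Draw a blue edge for each of the paths avoiding $B_H(1,\rho)$. All the $r(h_i)$ lie in one component of this graph.

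By Lemma 5.3, the ends of a blue edge have Gromov product at least $\rho-C$ in $H$. The graph has at most $n+2N_0$ vertices. So any two vertices joined by a blue path have Gromov product at least $\rho-C(n+2N_0)$. By the choice of $\rho$, the points $r(h_i)$ lie in distinct components of the blue subgraph. Connecting them requires at least $n-1$ red edges. Hence $n\le N_0+1$. ∎

## 6. Applications and generalizations

*Proof of Theorem A.* After passing to finite-index subgroups, we may assume that $G$ is free-by-$\mathbb Z$; the virtually free case is immediate. By Linton [Li2], a hyperbolic free-by-$\mathbb Z$ group embeds as a quasiconvex subgroup of a hyperbolic group $G'=F\rtimes\mathbb Z$ with $F$ of finite rank. Theorem 5.4 gives a uniformly finite-to-one Cannon–Thurston map $\partial H\to\partial G'$. Its image lies in the embedded copy of $\partial G$. ∎

Kielak and Linton [KL] proved that one-relator groups with torsion, and hyperbolic virtually compact special one-relator groups, are virtually free-by-cyclic. The preprint [OAI] proves that every hyperbolic one-relator group is virtually compact special. We use it only for the second sentence below.

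**Corollary 6.1.** *Every finitely generated subgroup of a finitely generated one-relator group with torsion has a uniformly finite-to-one Cannon–Thurston map. By [OAI], the same holds in every hyperbolic one-relator group.*

The boundary of a one-ended hyperbolic group is a locally connected continuum, and so is any continuous Hausdorff image of it. This gives an analog of the local connectivity theorem for Kleinian limit sets.

**Corollary 6.2.** *If $G$ is as in Theorem A, the limit set of every finitely generated one-ended subgroup of $G$ is locally connected.*

The bound in Theorem 5.4 depends on $H$. We end with the following question.

**Question 6.3.** For a fixed hyperbolic free-by-cyclic group, is there one bound on the Cannon–Thurston fibers of all its finitely generated subgroups?
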